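\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\A}{\mathbb A}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}
\newcommand{\g}{\mathfrak g}\newcommand{\p}{\mathfrak p}\newcommand{\q}{\mathfrak q}\newcommand{\fl}{\mathfrak l}\newcommand{\m}{\mathfrak m}
\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}\newcommand{\cL}{\mathcal L}\newcommand{\cS}{\mathcal S}\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\Vol}{Vol}

\title{Beyond the local bound for $K$-types of arbitrary rank and level}
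\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An automorphic form in a non-archimedean $K$-type of dimension $d$ is $O(d^{1/2})$ on compact sets, and this is sharp. We save a power of the level as soon as the form transforms by a character under some non-central algebraic subgroup, even after summing over the whole eigenspace. The result covers tempered representations of anisotropic groups of every type, and cuspidal $K$-types on $\PGL_n$. The level may be prime, powerful or highly composite.
\end{abstract}

\maketitle

\section{Introduction}

An $L^2$-normalised eigenfunction on a compact locally symmetric space obeys a pointwise bound that comes from local analysis alone. The sup-norm problem asks to beat this local bound by a power. What stands in the way is multiplicity: a $d$-dimensional space of functions on a probability space always contains a unit vector of sup-norm at least $d^{1/2}$. Iwaniec and Sarnak \cite{IS} overcame this on arithmetic surfaces by amplifying with Hecke operators. In the spectral aspect their method now reaches $\PGL_n$ \cite{BM} and most quasi-split groups \cite{Ma}, and it has been adapted to large archimedean $K$-types \cite{BHMM1,BHMM2}.

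In the level aspect multiplicity is built into the problem, because the unramified Hecke operators cannot separate the members of a $p$-adic $K$-type. Assing \cite{As} therefore studied $\Phi=(\sum_i|\phi_i|^2)^{1/2}$, where the $\phi_i$ form an orthonormal basis of a small $\GL_2(\Z_p)$-type of dimension $d$. For bounded spectral parameter he proved $\|\Phi\|_\infty\ll d^{11/12+\epsilon}$, with exponent $5/6$ in most cases. He then asked what happens in higher rank, and singled out the depth-zero supercuspidal representations of $\GL_3$.

On compact sets Sobolev's inequality already gives $\Phi\ll d^{1/2}$, for every group (Lemma~\ref{lm:sob}). So $d^{1/2}$ is the local bound, and arithmetic enters one step later. The forms one meets in practice, such as newforms, minimal vectors and Whittaker vectors, are eigenvectors of a subgroup of $K$. The question is whether this symmetry forces a saving over $d^{1/2}$. For $\GL_2$ many such savings are known, see for example \cite{BH,HNS,HS,KNS}. In higher rank there are the results of Hu \cite{Hu} on minimal vectors in the depth aspect and of Toma \cite{To} on newforms of large level, both for groups of type $\PGL_n$. These works treat particular vectors by means of explicit local information and lattice point counts. Here we give one argument that applies to any non-central algebraic subgroup and needs neither.

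\subsection{Set-up and main result}

Let $F$ be a number field with adele ring $\A$, and let $G$ be a connected reductive $F$-group with absolutely simple adjoint group. We allow two cases.
\begin{itemize}
\item \textbf{Case A:} $G$ is anisotropic over $F$, so that $[G]=G(F)\backslash G(\A)$ is compact.
\item \textbf{Case B:} $F=\Q$ and $G=\PGL_n$.
\end{itemize}
Give $[G]$ its probability measure. Fix an embedding $G\subset \SL_{n_0}$ and a sufficiently large finite set $\Sigma$ of places, containing the archimedean ones. For $v\notin\Sigma$ put $K_v=G(\cO_v)$, with principal congruence subgroups $K_v(m)$ and $K_v(0)=K_v$. Let $\q$ be an ideal coprime to $\Sigma$, of norm $q$, and put $K_\q=\prod_{\p\mid\q}K_\p$.

Let $\pi\subset L^2([G])$ be irreducible. By a \emph{type of level $\q$} we mean an irreducible $K_\q$-module $(\sigma,V)=\bigotimes_{\p\mid \q}(\sigma_\p,V_\p)$ of smooth vectors in $\pi$ with the following properties.
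\begin{enumerate}
\item[(i)] $V$ is fixed by $K_v$ for $v\notin\Sigma$, $v\nmid\q$.
\item[(ii)] If $\p^m\,\|\,\q$, then $K_\p(m)$ acts trivially and $K_\p(m-1)$ does not act by scalars.
\item[(iii)] $V$ is fixed by a given compact open subgroup $K_\Sigma$ at the finite places in $\Sigma$, and $\|X\phi\|_2\le C_X\|\phi\|_2$ for $\phi\in V$ and $X$ in the archimedean enveloping algebra.
\item[(iv)] In Case~B, $\sigma$ is cuspidal: no non-zero vector is fixed by $U(\Z/q\Z)$, where $U$ is the unipotent radical of any standard maximal parabolic subgroup.
\end{enumerate}
For semisimple $G$ condition (ii) just says that $\q$ is the exact level. Put $d=\dim V$.

For each $\p\mid\q$ let $\mathbf H_\p$ be a smooth closed $\cO_\p$-subgroup scheme of $G$. We require its special fibre to be connected, to have degree at most $C$ in $\SL_{n_0}$, and to have non-central Lie algebra. Maximal tori, root groups and parabolic subgroups are examples. Let $\chi$ be a character of $H=\prod_{\p\mid\q}\mathbf H_\p(\cO_\p)$. Choose an orthonormal basis $(\phi_i)$ of the $\chi$-eigenspace of $H$ in $V$ and define
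\[
\Phi_{H,\chi}(g)=\Big(\sum_i|\phi_i(g)|^2\Big)^{1/2}.
\]

Finally we need a weak form of temperedness. Call a prime $\fl\notin\Sigma$, $\fl\nmid\q$, \emph{split} if $G$ splits over $F_\fl$. Then $\pi_\fl$ is a subquotient of the normalised induction of an unramified character $\nu$ of a split maximal torus. Given $\theta>0$, call $\fl$ \emph{good} if $|\nu(\alpha^\vee(\varpi_\fl))|\le q^\theta$ for all roots $\alpha$. Our hypothesis is:
\begin{equation}
\text{for all $L\in[q^\theta,q]$, at least half of the split primes of norm $\le L$ are good.}\tag{$T_\theta$}
\end{equation}

\begin{theorem}\label{th:main}
There are $\delta,\theta>0$, depending only on $G$ and $F$, with the following property. If $\pi$ satisfies $(T_\theta)$, in particular if $\pi$ is tempered, then
\[
\Phi_{H,\chi}(g)\ll d^{1/2}q^{-\delta}
\]
for $g$ in any fixed compact subset of $[G]$, and so everywhere in Case~A. In particular every $H$-eigenvector $\phi\in V$ satisfies $|\phi(g)|\ll d^{1/2}q^{-\delta}\|\phi\|_2$ there.
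\end{theorem}

Implied constants may depend on $G$, $F$, $\Sigma$, $K_\Sigma$, $C$, the $C_X$ and the compact set. Since $d\ll q^{\dim G}$, the saving is also a power of $d$. Some symmetry is necessary, for in Case~A every $V$ contains a unit vector of sup-norm at least $d^{1/2}$.

The hypothesis $(T_\theta)$ is automatic for $\PGL_2$, $\PGL_3$ and their inner forms once $q$ is large. Indeed $\pi$ then corresponds to a cusp form of analytic conductor $O(q^3)$. Li's bound \cite{Li} for $L(1+\epsilon,\pi\times\tilde\pi)$ gives $\sum_{N\fl\le L}|\lambda_\pi(\fl)|^2\ll L^{1+\epsilon}q^\epsilon$, and in these degrees the Satake parameters are at most $|\lambda_\pi(\fl)|+2$. Thus in the $\GL_3$ example of \cite{As}, with trivial central character and $d\asymp p^3$, every Whittaker vector and every torus eigenvector is unconditionally $O(p^{3/2-\delta})$ on compact sets. Temperedness is also known, in every rank, for forms on definite unitary groups with cuspidal base change \cite{Ca}.

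Because the theorem controls a whole eigenspace, it also bounds periods. Let $E/F$ be quadratic, let $G=U(n+1)$ be an anisotropic unitary group for $E/F$, and let $G'=U(n)\subset G$. Let $\pi,\pi'$ be everywhere tempered automorphic representations of $G,G'$ which are unramified outside $\Sigma$ and $\q$. Suppose that their components at $\Sigma$ are fixed and have non-zero local Ichino--Ikeda integrals.

\begin{cor}\label{cor:sub}
Let $\q$ be a squarefree product of primes that split in $E$. For $\p\mid\q$ assume that $\pi_\p$ is supercuspidal of depth zero, and that the vectors in $\pi'_\p$ of principal level $\p$ contain a generic representation of $\GL_n(\cO/\p)$. Then, for some $\delta>0$,
\[
L(\tfrac12,\pi_E\times\tilde\pi'_E)\ll q^{\frac{n(n+1)}2-\delta}.
\]
\end{cor}

The conductor is $\asymp q^{2n(n+1)}$, so this is subconvex. One may take $\pi'_\p$ unramified, Steinberg or supercuspidal of depth zero. Hu and Nelson \cite{HN} proved such a bound in even depth at a single prime, and they pose the removal of the parity condition as a problem.

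The proof has two main ingredients. The first is a descending induction. The eigenspace of $H$ need not be nearly orthogonal to its translates, but it overlaps a translate essentially inside a space of the same kind for a larger subgroup (Lemma~\ref{lm:local}). This is modelled on the induction on dimension used by Shem-Tov and Silberman \cite{SS} for quantum limits. It removes all Hecke returns except those in one proper subgroup of $G(F)$, which is found by a height argument as in \cite{SV}. That subgroup can be as large as $SO(n)\subset SO(n+1)$, where the standard spherical amplifiers fail; see \cite{Ma,SS,FS}. The second ingredient is a non-spherical amplifier supported on directions that lead away from the subgroup (Lemma~\ref{lm:amp}).

\begin{rem}
We are far from the expected size of $\Phi_{H,\chi}$. Our $\delta$ is very small, and for the special vectors in the works cited above the known exponents are better. We have not been able to remove $(T_\theta)$ in general, or to remove (iv) in Case~B.
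\end{rem}

\section{Preliminary considerations}

Put $r=\dim G\ge3$ and $K^\Sigma=\prod_{v\notin\Sigma}K_v$, and inflate $\sigma$ to $K^\Sigma$. Let $\g$ be the Lie algebra of the derived group. Since $\Sigma$ is large, we have $G(\A)=G(F)G(F_\Sigma)K^\Sigma$. Moreover, outside $\Sigma$ the group $G$ is a reductive group scheme, $\g$ is free, $\Lie G$ is the direct sum of its centre and $\g$, and the Killing form $\langle\cdot,\cdot\rangle$ on $\g$ is perfect. The residue characteristics outside $\Sigma$ exceed any constant that we need, depending only on $G$.

The letter $A$ denotes a constant depending only on $G$ and $F$, which may change from line to line. For an operator $P$ we write $P^\gamma=\sigma(\gamma)^{-1}P\sigma(\gamma)$. We may assume that $q$ is large, since otherwise the theorem follows from Lemma~\ref{lm:sob}.

\subsection{Local considerations}

Let $\p^m\,\|\,\q$. Write $\F$ for the residue field, $p$ for its cardinality and $q_\p=p^m$.

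\begin{lemma}\label{lm:local}
There is $c=c(G)>0$ such that the following holds whenever $q_\p$ is large in terms of $G$ and $C$. There are sets $\cP_0,\dots,\cP_r$ of orthogonal projections on $V_\p$, with $\cP_r=\{0\}$, which have two properties.
\begin{enumerate}
\item Every eigenspace of a $K_\p$-conjugate of $\mathbf H_\p(\cO_\p)$ lies in the range of a member of $\cP_0$.
\item Let $i<r$ and $0\ne P\in\cP_i$. There are an integer $e\ge cm$ and a free direct summand $M$ of $\g/\p^e\g$, neither zero nor everything, such that every $\gamma\in K_\p$ with $\Ad(\gamma)M\ne M$ satisfies
\begin{equation}
PP^\gamma P\le P'+q_\p^{-c}\quad\text{for some }P'\in\cP_{i+1}.\label{eq:overlap}
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
We include $0$ in every $\cP_i$ and distinguish two cases.

\textbf{Case 1 ($m\ge2$).} Put $e_0=\lfloor m/2\rfloor$ and $e_{i+1}=\lceil e_i/2\rceil$, so that $e_i\ge 2^{-i}m/3$. The map $X\mapsto 1+\varpi^{m-e_0}X$ identifies $\Lie G/\p^{e_0}$ with $K_\p(m-e_0)/K_\p(m)$. The centre of $\Lie G$ acts by scalars. Fix an additive character $\psi$ of conductor $\cO_\p$ and decompose
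\[
V_\p=\bigoplus_{z\in\g/\p^{e_0}}V_z,\qquad X\in\g\text{ acting on $V_z$ by }\psi(\varpi^{-e_0}\langle X,z\rangle).
\]
The $z$ that occur form a single $K_\p$-orbit. By (ii) they are non-zero modulo $\p$.

By an affine subspace we mean a coset of a free direct summand. For an affine subspace $\mathcal A\subset\g/\p^{e_i}$ of codimension $i+1$, let $P_{\mathcal A}$ be the projection onto the sum of the $V_z$ with $z\bmod\p^{e_i}\in\mathcal A$. These projections make up $\cP_i$. Clearly $\cP_r=\{0\}$.

Choose $X\in\Lie\mathbf H_\p$ whose $\g$-component $X_0$ is non-zero modulo $\p$. By smoothness, the image of $\mathbf H_\p(\cO_\p)$ modulo $K_\p(m)$ contains $1+\varpi^{m-e_0}tX$ for all $t\in\cO_\p$. Hence $\langle X_0,z\rangle$ takes one value on all the $z$ which contribute to a given eigenspace. The same holds for conjugates, which proves (1).

Now let $P=P_{\mathcal A}\ne0$. Then $PP^\gamma P$ is the projection attached to the set $\mathcal A\cap\Ad(\gamma)^{-1}\mathcal A$. If $\mathcal A=\{z\}$, take $e=e_i$ and let $M$ be the line spanned by $z$. For $\gamma$ moving $M$ the intersection is empty.

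Otherwise $\mathcal A$ is a coset of some $M_0\neq0$. Take $e=e_{i+1}$ and $M=M_0\bmod\p^e$. Suppose that $\gamma$ moves $M$. Then some linear form vanishes on $\Ad(\gamma)^{-1}M_0$ and restricts on $M_0$ to $\varpi^t\lambda$, with $\lambda$ surjective and $t<e_{i+1}$. Differences of points of the intersection therefore satisfy $\lambda\equiv0\bmod\p^{e_i-t}$. Since $e_i-t\ge e_{i+1}$, the intersection reduces modulo $\p^{e_{i+1}}$ into an affine subspace of codimension $i+2$. This gives \eqref{eq:overlap} without the error term.

\textbf{Case 2 ($m=1$).} Put $w_i=p^{(10r)^{i-r}}$. Consider connected $\F$-subgroups $\mathbf J\subset G$ of dimension greater than $i$, of degree at most $C_i$, and with non-central Lie algebra. Here $C_0=C$, and the other $C_i$ are chosen below independently of $p$. Consider also sets $\mathcal R$ of irreducible representations of $\mathbf J(\F)$ with
\[
\sum_{\tau\in\mathcal R}(\dim\tau)^2\le w_i.
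\]
Let $\cP_i$ consist of the projections onto the $\mathcal R$-isotypic parts of $V_\p$. Then $\cP_r=\{0\}$. Property (1) holds because $\mathbf H_\p(\cO_\p)$ surjects onto $\mathbf H_\p(\F)$.

Let $P\ne0$ correspond to $(\mathbf J,\mathcal R)$. Take $e=1$ and let $M\neq 0$ be the projection of $\Lie\mathbf J$ to $\g/\p\g$. Suppose that $M$ is everything. Then $\mathbf J$ surjects onto the adjoint group, so it contains the derived group. Let $G^{sc}$ be the simply connected cover of the latter. Each $\tau\in\mathcal R$ has dimension at most $p^{1/2}<(p-1)/2$, so it is trivial on the image of $G^{sc}(\F)$ by \cite{LS}. This image contains the commutator subgroup of $G(\F)$. As $P\neq0$ and $\sigma_\p$ is irreducible, $\sigma_\p$ is a character, contrary to (ii). Thus $M$ is proper.

Suppose that $\gamma$ moves $M$. Then $\mathbf J$ and $\mathbf J^\gamma=\gamma^{-1}\mathbf J\gamma$ generate a connected group $\mathbf J'$ of larger dimension. The closures of the sets $(\mathbf J\mathbf J^\gamma)^j$ are irreducible, and they increase strictly until they reach $\mathbf J'$. So the multiplication map $(\mathbf J\times\mathbf J^\gamma)^r\to\mathbf J'$ is dominant. By the standard uniform degree bounds (see \cite{BGT}), $\mathbf J'$ has degree at most some $C_{i+1}$, and the fibres have the generic dimension outside a proper subvariety of bounded degree. A variety of bounded degree and dimension $j$ has $O(p^j)$ points, and a connected group of dimension $j$ has $\asymp p^j$ points. Write $J'=\mathbf J'(\F)$. It follows that the image of the uniform probability measure under the multiplication map is the sum of a function of size $O(1/|J'|)$ and a function of total mass $O(1/p)$.

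Write $w=w_i$. The idempotent that defines $P$ has coefficients at most $w/|\mathbf J(\F)|$. In the group algebra of $J'$ we therefore have
\[
(PP^\gamma)^r=\alpha+\alpha',\qquad \|\alpha\|_\infty\ll w^{2r}/|J'|,\qquad\|\alpha'\|_1\ll w^{2r}/p\le w^{-1}.
\]
We now use high multiplicity, as in \cite{SX}. Plancherel's formula gives
\[
\sum_\tau\dim\tau\cdot\|\tau(\alpha)\|^2\ll w^{4r}.
\]
Let $\mathcal R'$ be the set of irreducible representations $\tau$ of $J'$ with $\|\tau(\alpha)\|\ge w^{-1}$. Then $\sum_{\mathcal R'}(\dim\tau)^2\ll w^{8r+4}$, so this sum is at most $w^{10r}=w_{i+1}$ for large $p$. Hence $(\mathbf J',\mathcal R')$ defines a projection $P'\in\cP_{i+1}$. In any $\tau\notin\mathcal R'$ we have
\[
\|PP^\gamma P\|^{(2r-1)/2}=\|(PP^\gamma)^r\|\ll w^{-1}.
\]
Thus $PP^\gamma P\le P'+w^{-1/r}$ for large $p$. In both cases $c=(10r)^{-r}/r$ is admissible.
\end{proof}

\subsection{Reduction to an integral}

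Define $\Psi_0\colon[G]\to V$ by requiring $\phi(g)=\langle\phi,\Psi_0(g)\rangle$ for all $\phi\in V$. Then
\begin{equation}
\Psi_0(gk)=\sigma(k)^{-1}\Psi_0(g)\quad(k\in K^\Sigma),\qquad\int_{[G]}\|\Psi_0\|^2=d.\label{eq:equiv}
\end{equation}
If $P$ is the projection onto the $\chi$-eigenspace of $H$, then $\Phi_{H,\chi}=\|P\Psi_0\|$. By (iii), every fixed archimedean derivative $X\Psi_0$ has the same equivariance and has squared $L^2$-norm $O(d)$.

\begin{lemma}\label{lm:sob}
Fix a compact subset of $[G]$. There are a smooth, compactly supported, right $K_\Sigma$-invariant function $\rho\colon G(F_\Sigma)\to[0,1]$ and finitely many real differential operators $X$ such that, for $g$ in this subset and any orthogonal projection $P$ on $V$,
\[
\|P\Psi_0(g)\|^2\ll\max_{k\in K_\q}\sum_X\int_{G(F_\Sigma)}\rho(x)\,\|P^kX\Psi_0(x)\|^2\,dx.
\]
In particular $\|\Psi_0(g)\|\ll d^{1/2}$.
\end{lemma}

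\begin{proof}
We can represent $g$ by $xk^{-1}$, with $k\in K^\Sigma$ and $x$ in a fixed compact subset of $G(F_\Sigma)$. Then $\|P\Psi_0(g)\|=\|P^k\Psi_0(x)\|$. Apply Sobolev's inequality near $x$ to each coordinate of $P^k\Psi_0$ and add up. For the last claim take $P=1$.
\end{proof}

From now on let $\Psi$ be one of the functions $X\Psi_0$, and let $\Omega$ be the support of $\rho$. For a non-negative operator $B$ on $V$ put
\[
\m(B)=\frac1d\int_{G(F_\Sigma)}\rho(x)\langle B\Psi(x),\Psi(x)\rangle\,dx.
\]
This is additive and monotone in $B$, and $\m(1)\ll1$. Our task is to show that $\m(P)$ is small for the projections of Lemma~\ref{lm:local}.

\section{The amplifier}

In this section $\fl$ is a good prime of norm $\ell$, and we write $K=K_\fl$ and $\cO=\cO_\fl$. Choose a split maximal torus $T$ over $\cO$, with Weyl group $W$ and opposite Borel subgroups $B=TN$ and $\bar B=T\bar N$.

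By an \emph{amplifier} we mean a finitely supported function $\beta$ on $G(F_\fl)/K$ such that
\begin{equation}
\sum_y\beta(y)\pi(y)\phi=\phi\quad\text{for all }\phi\in\pi^K,\qquad\sum_y|\beta(y)|^2\ll q^{A\theta},\label{eq:amp}
\end{equation}
and such that $\|y\|_\fl\le\ell^{A_0}$ on its support. Here $\|y\|_v$ is the largest absolute value of an entry of $y$ or $y^{-1}$. The constant $A_0=A_0(G)$ is fixed so as to accommodate the finitely many cocharacters used below.

\subsection{A recurrence}

Let $\mu$ be a dominant cocharacter from a fixed finite set. Put $a=\mu(\varpi)$ and $D=[N(\cO):aN(\cO)a^{-1}]$.

\begin{lemma}\label{lm:rec}
Let $I\subset K$ be the preimage of either $B$ or $\bar B$ modulo $\fl$, with its probability measure. There are $c_j\ll q^{A\theta}$ such that
\[
\phi=\sum_{j=1}^{|W|}c_jD^{j/2}\int_I\pi(ka^j)\phi\,dk\qquad\text{for all }\phi\in\pi^K.
\]
\end{lemma}

\begin{proof}
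We may work in $\pi_\fl$. For either choice of $I$, the projection $\phi\mapsto\phi_N$ from $\pi_\fl^I$ to the Jacquet module $(\pi_\fl)_N$ is injective. This is the theorem of Borel and Casselman; see \cite[Theorem~7.9]{BK} for a version covering both positions of $I$. We have $I=(I\cap N)(I\cap\bar B)$ and $a^{-j}(I\cap\bar B)a^j\subset K$. Hence the $j$th integral projects to $a^j\phi_N$. By the Bruhat filtration of the principal series, the Jacquet module is annihilated by
\[
\prod_{w\in W}\big(1-D^{1/2}(w\nu)(a)^{-1}\,a\big).
\]
Since $\fl$ is good and the central character is unitary, $|(w\nu)(a)|^{-1}\le q^{A\theta}$. Expanding the product gives the claim.
\end{proof}

\subsection{Avoiding a subgroup}

Let $\End_0(\g)$ be the space of endomorphisms of trace zero, with $G$ acting by conjugation.

\begin{lemma}\label{lm:amp}
Let $0\ne\xi\in\End_0(\g)\otimes F_\fl$. There is an amplifier $\beta$ with the following property. If $h\in G(F_\fl)$ fixes $\xi$ and $y,y'$ lie in the support of $\beta$, then $hyK\ne K$, and $hyK=y'K$ implies $h\in K$.
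\end{lemma}

\begin{proof}
As $\g$ is absolutely irreducible, $\End_0(\g)$ is a sum of non-trivial irreducible representations. Replace $\xi$ by a non-zero component. It then lies in an irreducible representation $R$ whose highest weight $\omega\neq0$ belongs to a fixed finite subset of the root lattice. Let $R(\cO)$ be the Weyl module generated by a highest weight vector $v_\omega$. Its reduction is absolutely irreducible, because the residue characteristic is large. Scale $\xi$ to be primitive in $R(\cO)$.

Take $\mu=\sum_\alpha\langle\omega,\alpha^\vee\rangle\alpha^\vee$, summed over all roots. This is the image of $\omega$ under a $W$-invariant inner product. So $\mu$ is dominant, and $\omega$ is the only weight of $R$ at which $\langle\cdot,\mu\rangle$ attains its maximum $b>0$. The parabolic subgroup $P_\mu\supset B$ defined by $\mu$ is the stabiliser of the line through $v_\omega$, also modulo $\fl$.

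Let $\mathcal K$ be the set of $\kappa\in K$ for which the $v_\omega$-coordinate of $\kappa^{-1}\xi$ is a unit. Modulo $\fl$ this coordinate is a regular function of bounded degree on $G$, and it is non-zero by irreducibility. Hence $\Vol(\mathcal K)=1-O(1/\ell)\ge1/2$. Moreover $\mathcal K$ is right invariant under the preimage $I$ of $\bar B$. Apply $\pi(\kappa)$ to Lemma~\ref{lm:rec} for this $I$ and average over $\kappa\in\mathcal K$. This gives
\[
\phi=\frac1{\Vol(\mathcal K)}\sum_{j=1}^{|W|}c_jD^{j/2}\int_{\mathcal K}\pi(\kappa a^j)\phi\,d\kappa,
\]
which defines $\beta$. The fibres of $\kappa\mapsto\kappa a^jK$ have volume at most $D^{-j}$. Therefore $\sum|\beta(y)|^2\ll\sum|c_j|^2$, and $\beta$ is an amplifier.

For $y=\kappa a^j$ with $\kappa\in\mathcal K$ we have
\begin{equation}
y^{-1}\xi\in\varpi^{-jb}\big(\cO^\times v_\omega+\varpi R(\cO)\big).\label{eq:lead}
\end{equation}
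If $hy\in K$, then $y^{-1}\xi=(hy)^{-1}\xi$ is integral, which contradicts \eqref{eq:lead}.

Next suppose that $hy=y'k$, with $y'=\kappa'a^{j'}$ and $k\in K$. Then $ky^{-1}\xi=y'^{-1}\xi$. By \eqref{eq:lead} we get $j=j'$, and $k$ fixes the line through $v_\omega$ modulo $\fl$. So $k=\bar uk_0$, where $k_0\in P_\mu(\cO)$ and $\bar u$ lies in the opposite unipotent radical. Consequently
\[
h=\kappa'\,\bar u_1k_1\,\kappa^{-1},\qquad\bar u_1=a^j\bar ua^{-j},\qquad k_1=a^jk_0a^{-j}\in K.
\]
It remains to show that $\bar u_1\in K$. Put $\xi_1=k_1\kappa^{-1}\xi$. Both $\xi_1$ and $\bar u_1\xi_1=\kappa'^{-1}\xi$ are integral. They have the same $v_\omega$-coordinate $s$, which is a unit. Write $\bar u_1=\prod_\alpha\exp(t_\alpha X_{-\alpha})$, where $\alpha$ runs over the roots with $\langle\omega,\alpha^\vee\rangle>0$. Suppose that some $t_\alpha$ is not integral, and choose such an $\alpha$ of least height. The component of $\bar u_1\xi_1$ of weight $\omega-\alpha$ is $st_\alpha X_{-\alpha}v_\omega$ plus terms that involve only roots of smaller height. Those terms are integral. But $X_{-\alpha}v_\omega$ is primitive, since $X_\alpha X_{-\alpha}v_\omega=\langle\omega,\alpha^\vee\rangle v_\omega$ is. This contradicts the integrality of $\bar u_1\xi_1$.
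\end{proof}

\section{A bound via the pre-trace inequality}

Assume $(T_\theta)$. Fix an orthogonal projection $P$ on $V$ and a parameter $L\in[q^\theta,q]$. Let $\cL$ be the set of good primes of norm at most $L$. By Chebotarev's theorem $\sharp\cL\gg L/\log L$. Suppose that an amplifier $\beta_\fl$ has been chosen for every $\fl\in\cL$.

Define $f\colon G(\A)\to V$, supported on $\Omega K^\Sigma$, by
\[
f(xk)=\rho(x)\,\sigma(k)^{-1}P\Psi(x)\qquad(x\in G(F_\Sigma),\ k\in K^\Sigma).
\]
Put
\[
f_\cL(g)=\sum_{\fl\in\cL}\sum_y\beta_\fl(y)f(y^{-1}g),\qquad \mathcal I(\gamma)=\int_{G(\A)}\langle f_\cL(\gamma g),f_\cL(g)\rangle\,dg\quad(\gamma\in G(F)).
\]
Then $\mathcal I(\gamma)$ vanishes outside the set
\[
\Gamma_L=\Big\{\gamma\in G(F)\colon\ \gamma_\Sigma\in\Omega\Omega^{-1},\ \gamma_\q\in K_\q,\ \prod_{v\notin\Sigma}\|\gamma\|_v\le L^{2A_0}\Big\}.
\]
This set does not depend on the amplifiers. Its elements have height $O(L^A)$, so $\sharp\Gamma_L\ll L^A$.

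\begin{lemma}\label{lm:pre}
We have
\[
(\sharp\cL)^2\,\m(P)^2\ll\frac1d\sum_{\gamma\in\Gamma_L}\mathcal I(\gamma)
\]
and, for $\gamma\in\Gamma_L$,
\begin{equation}
\mathcal I(\gamma)\ll d\,\m(PP^\gamma P)^{1/2}\sum_{\fl,\fl'\in\cL}\ \sum_{\gamma y'K^\Sigma=yK^\Sigma}|\beta_\fl(y)\beta_{\fl'}(y')|,\label{eq:geom}
\end{equation}
where the equality of cosets is taken at the places outside $\Sigma$.
\end{lemma}

\begin{proof}
The complex conjugates of the coordinates of $\Psi$ lie in $\pi$. Hence \eqref{eq:amp} gives $\sum_y\overline{\beta_\fl(y)}\Psi(xy)=\Psi(x)$. Together with \eqref{eq:equiv} this yields
\[
\sharp\cL\cdot d\,\m(P)=\int_{G(\A)}\langle\Psi(g),f_\cL(g)\rangle\,dg=\int_{[G]}\Big\langle\Psi(g),\sum_{\gamma\in G(F)}f_\cL(\gamma g)\Big\rangle dg.
\]
The first claim follows from Cauchy--Schwarz and unfolding.

A pair $y,y'$ contributes to $\mathcal I(\gamma)$ only if $\gamma y'K^\Sigma=yK^\Sigma$. It then contributes $\beta_\fl(y)\overline{\beta_{\fl'}(y')}$ times
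\[
\int_{G(F_\Sigma)}\rho(\gamma_\Sigma x)\rho(x)\,\langle\Psi(\gamma_\Sigma x),P\sigma(\gamma)P\Psi(x)\rangle\,dx.
\]
Since $\|P\sigma(\gamma)P\Psi\|^2=\langle PP^\gamma P\Psi,\Psi\rangle$, Cauchy--Schwarz gives \eqref{eq:geom}.
\end{proof}

The next lemma shows that, with the right amplifiers, we may disregard any set of $\gamma$ that does not act absolutely irreducibly on $\g$.

\begin{lemma}\label{lm:key}
Let $\cS\subset\Gamma_L$, and suppose that $\Ad(\cS)$ generates a proper unital $F$-subalgebra of $\End(\g_F)$. Then
\[
\m(P)^2\ll q^{A\theta}\Big(\frac{(\log q)^2}L+L^A\max_{\gamma\in\Gamma_L\setminus\cS}\m(PP^\gamma P)^{1/2}\Big).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:amp} and \eqref{eq:geom}, the elements outside $\cS$ are accounted for by the second term, whatever the amplifiers are. So it suffices to find a subgroup $\Lambda\supset\cS$ of $G(F)$ and amplifiers such that
\begin{equation}
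\sum_{\gamma\in\Lambda}\mathcal I(\gamma)\ll d\,q^{A\theta}\,\sharp\cL\,\log q.\label{eq:goal}
\end{equation}
Let $\mathbf S$ be the identity component of the Zariski closure of the group generated by $\cS$. Write $\Gamma_0$ for the fixed finite set $G(F)\cap\Omega\Omega^{-1}K^\Sigma$.

\textbf{Case 1 ($\mathbf S$ is reductive).} This is always so in Case~A, where $G(F)$ has no non-trivial unipotent elements. The algebra generated by $\Ad(\cS)$ is proper and acts semisimply. By the double centraliser theorem it commutes with a non-scalar endomorphism. Hence $\cS$ fixes some $0\ne\xi\in\End_0(\g_F)$. Let $\Lambda$ be the stabiliser of $\xi$ in $G(F)$, and take the amplifiers of Lemma~\ref{lm:amp}.

For $\gamma\in\Lambda$ that lemma shows that there are no terms with $\fl\ne\fl'$ in \eqref{eq:geom}. It also shows that a term with $\fl=\fl'$ forces $\gamma\in K_\fl$, and so $\gamma\in\Gamma_0$. For each such $\gamma$ the sum in \eqref{eq:geom} is at most $\sum_\fl\sum_y|\beta_\fl(y)|^2$. This proves \eqref{eq:goal}.

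\textbf{Case 2 ($\mathbf S$ is not reductive).} Then $G=\PGL_n$ over $\Q$. Lift $\cS$ to primitive integral matrices; their entries are $O(L^A)$. The algebra they generate in $M_n(\Q)$ has a basis of words of bounded length. Its radical $\mathfrak r$ is non-zero, and it is the kernel of the trace form. So $\mathfrak r\Q^n$ is a non-zero proper $\cS$-stable subspace, spanned by integral vectors of size $O(L^A)$. Its stabiliser $Q$ is therefore conjugate to a standard maximal parabolic subgroup by an element of $\SL_n(\Z)$ of size $O(L^A)$. We take $\Lambda=Q(\Q)$.

Let $U\cong\mathbb G_a^b$ be the unipotent radical of $Q$. Let $a_\ell\in Q(\Q_\ell)$ be the corresponding conjugate of $\operatorname{diag}(\ell,\dots,\ell,1,\dots,1)$, which acts on $U$ as multiplication by $\ell$. Lemma~\ref{lm:rec}, with $I$ the preimage of $B\subset Q$, provides an amplifier with the value $c_{j,\ell}\,\ell^{-bj/2}$ on $U(\Z_\ell)a_\ell^jK_\ell$.

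Consider the Hilbert space of square integrable $V$-valued functions $\varphi$ on $Q(\Q)\backslash G(\A)$ with the equivariance \eqref{eq:equiv}. It contains $\tilde f(g)=\sum_{\gamma\in Q(\Q)}f(\gamma g)$. Since $\Gamma_0$ is finite, $\tilde f$ and its first derivatives have squared norm $O(d)$. For $\ell\in\cL$, a function $\varphi$ is determined by its values at those $g$ with $g_\ell\in Q(\Q_\ell)$. At such $g$ define
\[
S_\ell\varphi(g)=\ell^{-b/2}\varphi(ga_\ell^{-1}),\qquad\Pi_\ell\varphi(g)=\ell^{-b}\sum_{u\in U(\ell^{-1}\Z_\ell)/U(\Z_\ell)}\varphi(gu).
\]
The map $g\mapsto ga_\ell^{-1}$ on $Q(\Q_\ell)/Q(\Z_\ell)$ is well defined, left equivariant and surjective, and its fibres have $\ell^b$ elements. The operator $\Pi_\ell$ averages over these fibres. So $S_\ell$ is an isometry, and $\Pi_\ell$ is the orthogonal projection onto its range. Operators at different primes commute. Hence, for $\ell\ne\ell'$ and $j,j'\ge1$,
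\[
|\langle S_\ell^j\tilde f,S_{\ell'}^{j'}\tilde f\rangle|=|\langle S_\ell^j\Pi_{\ell'}\tilde f,S_{\ell'}^{j'}\Pi_\ell\tilde f\rangle|\le\|\Pi_\ell\tilde f\|\,\|\Pi_{\ell'}\tilde f\|.
\]
By unfolding we conclude that
\begin{equation}
\sum_{\gamma\in Q(\Q)}\mathcal I(\gamma)=\Big\|\sum_{\ell\in\cL}\sum_jc_{j,\ell}S_\ell^j\tilde f\Big\|^2\ll q^{A\theta}\,\sharp\cL\,\Big(d+\sum_{\ell\in\cL}\|\Pi_\ell\tilde f\|^2\Big).\label{eq:par}
\end{equation}

For $x\in\Omega$ expand $u\mapsto\tilde f(ux)$ in a Fourier series on $U(\Q)\backslash U(\A)$, with coefficients $\hat f(\zeta,x)$ for $\zeta\in\Q^b$. They vanish unless $N_0q\zeta\in\Z^b$, where $N_0$ is a fixed integer composed of primes in $\Sigma$. The coefficient $\hat f(0,x)$ is fixed by $U(\Z/q\Z)$, so it vanishes by (iv). The projection $\Pi_\ell$ keeps exactly the frequencies divisible by $\ell$. A frequency $\zeta\ne0$ is thus kept for at most
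\[
\log_2(N_0q|\zeta|)\ll\log q+(|\zeta|/L^A)^2
\]
primes $\ell\in\cL$. The lattice $\log U(\Z)$ has a basis of vectors $Y$ of size $O(L^A)$. As $U$ is abelian, differentiating $\tilde f(ux)$ in $u$ along $Y$ is the same as applying the right derivative $\Ad(x_\infty)^{-1}Y$. By Parseval's identity,
\[
\sum_\zeta(|\zeta|/L^A)^2\|\hat f(\zeta,x)\|^2\ll\sum_Z\int_{U(\Q)\backslash U(\A)}\|Z\tilde f(ux)\|^2du,
\]
where $Z$ runs over a fixed basis of $\g_{\mathbb R}$. All these functions are supported on $Q(\Q)U(\A)\Omega K^\Sigma$. Integrating over $Q(\Q)U(\A)\backslash G(\A)$ therefore gives $\sum_\ell\|\Pi_\ell\tilde f\|^2\ll d\log q$. Now \eqref{eq:goal} follows from \eqref{eq:par}.
\end{proof}

It remains to run the induction. Let $\cT_0$ be the set of primes $\p\mid\q$ for which $q_\p$ is large enough for Lemma~\ref{lm:local}. For $\cT\subset\cT_0$ write $q_\cT=\prod_{\p\in\cT}q_\p$. Note that $q_{\cT_0}\gg q$.

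\begin{lemma}\label{lm:ind}
Let $0\le i\le r$ and $0<\eta\le1$. There are $\delta,\theta>0$, depending only on $G$, $F$ and $\eta$, with the following property. Assume $(T_\theta)$, let $\cT\subset\cT_0$ satisfy $q_\cT\ge q^\eta$, and let $P=\bigotimes_{\p\in\cT}P_\p$ with every $P_\p\in\cP_i$. Then $\m(P)\ll q^{-\delta}$.
\end{lemma}

\begin{proof}
For $i=r$ we have $P=0$. Let $i<r$ and $P\ne0$. Put $\eta'=\eta/(2r^4)$, and by descending induction let $\delta',\theta'$ be the exponents for $i+1$ and $\eta'/2$. We take $\theta\le\theta'$, so that $(T_\theta)$ implies $(T_{\theta'})$.

Lemma~\ref{lm:local} attaches to each $P_\p$ a summand $M_\p$ of $\g/\p^{e_\p}\g$. For $\gamma\in K_\q$ let $\cT_\gamma$ be the set of $\p\in\cT$ at which $\gamma$ moves $M_\p$. By \eqref{eq:overlap},
\[
PP^\gamma P\le\bigotimes_{\p\in\cT_\gamma}(P'_\p+q_\p^{-c})=\sum_{\cT'\subset\cT_\gamma}q_{\cT_\gamma\setminus\cT'}^{-c}\bigotimes_{\p\in\cT'}P'_\p,\qquad P'_\p\in\cP_{i+1}.
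\]
There are $O_\epsilon(q^\epsilon)$ terms. Suppose that $q_{\cT_\gamma}\ge q^{\eta'}$. In each term either $q_{\cT'}\ge q^{\eta'/2}$, so that the induction hypothesis applies, or the scalar factor is at most $q^{-c\eta'/2}$. Thus
\begin{equation}
\m(PP^\gamma P)\ll q^{-\kappa},\qquad\kappa=\tfrac12\min(\delta',c\eta'/2).\label{eq:trans}
\end{equation}

Put $L=q^\lambda$ with $\lambda>0$ small, and let $\cS$ be the set of $\gamma\in\Gamma_L$ with $q_{\cT_\gamma}<q^{\eta'}$. We claim that $\Ad(\cS)$ generates a proper subalgebra of $\End(\g_F)$. Otherwise $\End(\g_F)$ has a basis of at most $r^2$ words in $\Ad(\cS)$, each of length at most $r^2$. Let $\Delta\in F^\times$ be the determinant of this basis with respect to a fixed basis that is integral and unimodular outside $\Sigma$. The definition of $\Gamma_L$ gives $\prod_v\max(1,|\Delta|_v)\ll L^A$.

At most $r^4$ elements of $\cS$ occur in these words. Let $\cT_1$ be the set of $\p\in\cT$ at which all of them preserve $M_\p$. Then $q_{\cT_1}\ge q^{\eta-r^4\eta'}=q^{\eta/2}$. For $\p\in\cT_1$ all the words have a common zero entry modulo $\p^{e_\p}$ in a basis adapted to $M_\p$. So $|\Delta|_\p\le q_\p^{-c}$. The product formula now yields $1\ll L^Aq^{-c\eta/2}$. This is false for large $q$ if $A\lambda\le c\eta/4$, and the claim follows.

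We may therefore apply Lemma~\ref{lm:key}. If also $A\lambda\le\kappa/4$ and $\theta\le\lambda$, then \eqref{eq:trans} gives
\[
\m(P)^2\ll q^{A\theta}\big(q^{-\lambda}(\log q)^2+q^{-\kappa/4}\big).
\]
For small $\theta$ this is bounded by a negative power of $q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $P$ be the projection onto the $\chi$-eigenspace of $H$, and let $k\in K_\q$. By Lemma~\ref{lm:local}(1) we have $P^k\le\bigotimes_{\p\in\cT_0}P_\p$ with $P_\p\in\cP_0$. Lemma~\ref{lm:ind}, with $i=0$ and $\eta=1/2$, gives $\m(P^k)\ll q^{-\delta}$ for each of the functions $\Psi=X\Psi_0$. Lemma~\ref{lm:sob} then shows that $\Phi_{H,\chi}(g)^2\ll dq^{-\delta}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sub}]
For $\p\mid\q$ the representation $\pi_\p$ is compactly induced from $F_\p^\times K_\p$, starting from a cuspidal representation $\sigma_\p$ of $\GL_{n+1}(\cO/\p)$. Together with a fixed vector at $\Sigma$, these define a type $V$ of level $\q$ with $d\le q^{n(n+1)/2}$. The restriction of $\sigma_\p$ to $\GL_n(\cO/\p)$ is the Gelfand--Graev representation \cite{Ge}. So some irreducible representation $\tau$ of $K'_\q=\prod_{\p\mid\q}\GL_n(\cO_\p)$ occurs both in $V$ and in $\pi'$. Let $\phi_1,\dots,\phi_{d'}\in V$ and $\phi'_1,\dots,\phi'_{d'}\in\pi'$ be matching orthonormal bases of pure tensors for two copies of $\tau$. We fix their components at $\Sigma$ so that the local integrals there are non-zero.

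The Ichino--Ikeda formula is proved for everywhere tempered representations in \cite{BCZ}. It expresses the squared period as $L(\frac12,\pi_E\times\tilde\pi'_E)/(L(1,\pi,\Ad)L(1,\pi',\Ad))$ times normalised local integrals of matrix coefficients, up to a factor $\asymp1$. At $\p\mid\q$ the matrix coefficient of $\phi_1$ is supported on $F_\p^\times K_\p$, which meets $\GL_n(F_\p)$ in $\GL_n(\cO_\p)$. By Schur orthogonality the local integral at $\q$ is therefore $1/d'$. The normalising factors at $\q$ are $q^{o(1)}$, and the adjoint $L$-values are $O(q^\epsilon)$ by temperedness. Hence
\[
L(\tfrac12,\pi_E\times\tilde\pi'_E)\ll q^\epsilon d'\,\Big|\int_{[G']}\phi_1\overline{\phi'_1}\Big|^2.
\]

Now let $H$ be the centre of $K'_\q$. It is not central in $G$, and it acts on $\tau$ by a character $\chi$. (The centre of the smaller group also plays a key role in \cite{Ne}.) Averaging the period over right translation by $K'_\q$ gives
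\[
\Big|\int_{[G']}\phi_1\overline{\phi'_1}\Big|=\frac1{d'}\Big|\int_{[G']}\sum_{i=1}^{d'}\phi_i\overline{\phi'_i}\Big|\ll\frac{\|\Phi_{H,\chi}\|_\infty}{\sqrt{d'}}.
\]
So the $L$-value is $O(q^\epsilon\|\Phi_{H,\chi}\|_\infty^2)$, and Theorem~\ref{th:main} completes the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{As} E. Assing, \emph{The sup-norm problem beyond the newform}, arXiv:2111.01893.
\bibitem{BCZ} R. Beuzart-Plessis, P.-H. Chaudouard and M. Zydor, \emph{The global Gan--Gross--Prasad conjecture for unitary groups: the endoscopic case}, Publ. Math. IH\'ES 135 (2022), 183--336.
\bibitem{BHMM1} V. Blomer, G. Harcos, P. Maga and D. Mili\'cevi\'c, \emph{Beyond the spherical sup-norm problem}, arXiv:2107.05973.
\bibitem{BHMM2} V. Blomer, G. Harcos, P. Maga and D. Mili\'cevi\'c, \emph{The non-spherical sup-norm problem for $\GL(n)$ and generalized spherical functions}, arXiv:2609.19121.
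\bibitem{BH} V. Blomer and R. Holowinsky, \emph{Bounding sup-norms of cusp forms of large level}, Invent. Math. 179 (2010).
\bibitem{BM} V. Blomer and P. Maga, \emph{Subconvexity for sup-norms of automorphic forms on $\PGL(n)$}, arXiv:1405.6691.
\bibitem{BGT} E. Breuillard, B. Green and T. Tao, \emph{Approximate subgroups of linear groups}, Geom. Funct. Anal. 21 (2011).
\bibitem{BK} C. Bushnell and P. Kutzko, \emph{Smooth representations of reductive $p$-adic groups: structure theory via types}, Proc. London Math. Soc. 77 (1998).
\bibitem{Ca} A. Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. 161 (2012).
\bibitem{FS} A. de Faveri and Z. Shem-Tov, \emph{Mass equidistribution for lifts on hyperbolic $4$-manifolds}, arXiv:2603.01817.
\bibitem{Ge} S. I. Gelfand, \emph{Representations of the full linear group over a finite field}, Math. USSR Sb. 12 (1970).
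\bibitem{Hu} Y. Hu, \emph{Sup norm on $\PGL_n$ in depth aspect}, arXiv:1809.00617.
\bibitem{HN} Y. Hu and P. Nelson, \emph{Subconvex bounds for $U_{n+1}\times U_n$ in horizontal aspects}, arXiv:2309.06314.
\bibitem{HNS} Y. Hu, P. Nelson and A. Saha, \emph{Some analytic aspects of automorphic forms on $\GL(2)$ of minimal type}, arXiv:1709.10362.
\bibitem{HS} Y. Hu and A. Saha, \emph{Sup-norms of eigenfunctions in the level aspect for compact arithmetic surfaces, II}, arXiv:1905.06295.
\bibitem{IS} H. Iwaniec and P. Sarnak, \emph{$L^\infty$ norms of eigenfunctions of arithmetic surfaces}, Ann. of Math. 141 (1995).
\bibitem{KNS} I. Khayutin, P. Nelson and R. Steiner, \emph{Theta functions, fourth moments of eigenforms, and the sup-norm problem II}, arXiv:2207.12351.
\bibitem{LS} V. Landazuri and G. Seitz, \emph{On the minimal degrees of projective representations of the finite Chevalley groups}, J. Algebra 32 (1974).
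\bibitem{Li} X. Li, \emph{Upper bounds on $L$-functions at the edge of the critical strip}, Int. Math. Res. Not. (2010).
\bibitem{Ma} S. Marshall, \emph{Upper bounds for Maass forms on semisimple groups}, arXiv:1405.7033.
\bibitem{Ne} P. Nelson, \emph{Spectral aspect subconvex bounds for $U_{n+1}\times U_n$}, arXiv:2012.02187.
\bibitem{SX} P. Sarnak and X. Xue, \emph{Bounds for multiplicities of automorphic representations}, Duke Math. J. 64 (1991).
\bibitem{SS} Z. Shem-Tov and L. Silberman, \emph{Homogeneity of arithmetic quantum limits for hyperbolic $4$-manifolds}, arXiv:2402.18218; see also arXiv:2206.05955.
\bibitem{SV} L. Silberman and A. Venkatesh, \emph{Entropy bounds and quantum unique ergodicity for Hecke eigenfunctions on division algebras}, arXiv:1606.02267.
\bibitem{To} R. Toma, \emph{The sup-norm problem for newforms of large level on $\PGL(n)$}, preprint (2024).
\end{thebibliography}

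\end{document}
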